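\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\nn}{\mathbb{N}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1:}}
\newcommand{\substep}[1]{\smallskip\noindent{\it Step #1:}}
\newcommand{\pf}[1]{\noindent{\it Proof of Lemma \ref{#1}:}}
\newcommand{\fin}{\hfill$\Box$}

\title[The $Q$-curvature flow]{Concentration phenomena for the $Q$-curvature flow:\\ the case of arbitrary total curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $(M,g_0)$ be a closed manifold of even dimension $n\geq4$, with critical GJMS operator $P$ and total $Q$-curvature $\kappa$. We consider the flow $\partial_tg=-(Q_g-\kappa)g$ of conformal metrics of volume one. Brendle proved that it is global and converges when $P$ is positive and $\kappa$ is less than the total curvature $\Lambda$ of the round sphere. We give a necessary and sufficient condition for all solutions to be global. In particular, no restriction on $\kappa$ is needed when $P$ is positive. A solution then either converges or concentrates in infinite time. Concentration is never faster than exponential, and it is exponential if $\kappa\notin\Lambda\nn$. For $\Lambda<\kappa<2\Lambda$, we prove that the $Q$-curvature stays bounded along every solution, and we determine the concentrating solutions up to a bounded error. They form a single bubble, whose energy $\kappa$ is not quantized. No symmetry is assumed.
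\end{abstract}
\maketitle

\section{Introduction}
Let $(M,g_0)$ be a closed connected Riemannian manifold of even dimension $n\geq4$ and volume one. Let $P$ be its critical GJMS operator \cite{gjms}, which is the Paneitz operator if $n=4$, and let $Q_0$ be its $Q$-curvature \cite{branson}. The operator $P$ is self-adjoint, it vanishes on constants, and its leading part is $\Delta^{n/2}$, where $\Delta=-\operatorname{div}\nabla$. The $Q$-curvature of $g=e^{2u}g_0$ is given by
\begin{equation}\label{eq:Q}
Pu+Q_0=Q_ge^{nu},
\end{equation}
so that $\kappa=\int_MQ_g\,dv_g$ depends only on the conformal class. For the round sphere, $\kappa$ equals $\Lambda=(n-1)!\,|\mathbb S^n|$, which is $16\pi^2$ if $n=4$. The $Q$-curvature flow $\partial_tg=-(Q_g-\kappa)g$ of metrics $g(t)=e^{2u(\cdot,t)}g_0$ of volume one reads
$$2\,\partial_tu=\kappa-e^{-nu}(Pu+Q_0),\qquad \int_Me^{nu}\,dv_{g_0}=1.\eqno{(E)}$$
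This is a parabolic equation of order $n$. Each smooth initial metric of volume one generates a unique smooth solution on a maximal interval $[0,T)$. We ask when $T=+\infty$, and what happens as $t\to+\infty$. The simplest outcome is convergence to a metric of constant $Q$-curvature. However, the leading part of \eqref{eq:Q} is invariant under $u\mapsto u(\mu\,\cdot)+\ln\mu$, and this allows the volume to concentrate. The model is the family of round bubbles $\ln\frac{2\mu}{\mu^2+|x|^2}$ on $\rr^n$, whose energy, that is total $Q$-curvature, is $\Lambda$.

\medskip\noindent In dimension two, $(E)$ is the Ricci flow, which always converges \cite{hamilton,chow}. There the maximum principle is available, and $\kappa\leq\Lambda$ by the Gauss--Bonnet formula. Both facts fail in higher dimensions.

\medskip\noindent Concentration is well understood for sequences of solutions of \eqref{eq:Q} whose curvatures converge uniformly to a positive constant. If $\Ker P=\rr$, the energy is quantized in multiples of $\Lambda$, see Druet--Robert \cite{dr}, Malchiodi \cite{malchiodi} and Martinazzi \cite{mar2}. This extends the theory of Br\'ezis--Merle \cite{bm} and Li--Shafrir \cite{ls}. On domains of $\rr^4$, Adimurthi--Robert--Struwe \cite{ars} found a second mechanism, governed by nonpositive functions in the kernel of $\Delta^2$. For radial solutions, Robert \cite{robert} proved that the concentrating energy can be any number in $[0,16\pi^2]$, and that none of it is lost in the neck.

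\medskip\noindent Along the flow, nothing is known beforehand about the curvature, not even a bound. Brendle \cite{brendle} proved global existence and convergence when $P\geq0$, $\Ker P=\rr$ and $\kappa<\Lambda$. The round sphere was treated by Brendle \cite{brendle2} and Malchiodi--Struwe \cite{ms}, and some operators with a larger kernel by Fardoun--Regbaoui \cite{fr1}, for $\kappa<0$. If $\kappa>\Lambda$, the functional that generates the flow is unbounded from below. In dimension four, for $P\geq 0$, $\Ker P=\rr$ and $\kappa\notin\Lambda\nn$, constant $Q$-curvature metrics still exist by Djadli--Malchiodi \cite{dm}, and Fardoun--Regbaoui \cite{fr2} proved global existence and convergence of the solutions along which the functional stays bounded. To our knowledge, it was not known whether the other solutions are global, nor how they behave. Our first result settles the question of global existence in every conformal class.

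\begin{thm}\label{thm:global}
All solutions of $(E)$ are defined on $[0,+\infty)$ if and only if $P\geq0$ and
\begin{equation}\label{eq:K}
\int_MQ_0\varphi\,dv_{g_0}\geq0\quad\hbox{for all }\varphi\in\Ker P\hbox{ such that }\max_M\varphi=0.
\end{equation}
In particular, if $P\geq0$ and $\Ker P=\rr$, all solutions are global, whatever the value of $\kappa$.
\end{thm}

\noindent The functions $\varphi$ in \eqref{eq:K} are the counterparts of the nonpositive biharmonic functions of \cite{ars,robert}. If $\kappa>0$, applying \eqref{eq:K} to $\varphi-\max\varphi$ and to $\min\varphi-\varphi$ shows that it is equivalent to $\Ker P=\rr$. We next describe the long-time behavior in the range not covered by \cite{brendle}. Balls $B(x,r)$ and distances $d$ always refer to $g_0$.

\begin{thm}\label{thm:asym}
Assume that $P\geq0$, $\Ker P=\rr$ and $\kappa\geq\Lambda$. Each solution of $(E)$ has exactly one of the following behaviors.

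\smallskip(i) As $t\to+\infty$, $g(t)$ converges smoothly to a metric of constant $Q$-curvature.

\smallskip(ii) There is $\delta(t)\to0$ such that the complement of some $\lfloor\kappa/\Lambda\rfloor$ balls of radius $\delta(t)$ has $g(t)$-volume at most $\delta(t)$. Moreover, there is $C>0$ such that
$$\lim_{t\to+\infty}\sup_{x\in M}\operatorname{Vol}_{g(t)}B(x,e^{-Ct})=0\quad\hbox{and}\quad\int_0^t\!\!\int_M(Q_g-\kappa)^2\,dv_g\,ds\leq Ct\ \hbox{ for }t\geq1.$$

\smallskip\noindent If $\kappa\notin\Lambda\nn$, then (ii) occurs for a nonempty open set of initial metrics, and both rates are attained: for $t$ large, one can take $\delta(t)=e^{-t/C}$, and the double integral is at least $t/C$.
\end{thm}

\noindent Between the first two multiples of $\Lambda$ we obtain much more.

\begin{thm}\label{thm:one}
Assume that $P\geq0$, $\Ker P=\rr$ and $\Lambda<\kappa<2\Lambda$, and let $a=2\kappa/\Lambda$. Along each solution of $(E)$, $Q_{g(t)}$ is bounded on $M\times[0,+\infty)$. In case (ii) of Theorem \ref{thm:asym}, there are $x_\infty\in M$ and $C>0$ such that the following holds, with $\mu(t)=e^{-u(x_\infty,t)}$.

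\smallskip\noindent(ii.a) For all $x\in M$ and $t\geq0$,
$$\left|u(x,t)-\ln\frac{\mu(t)^{a-1}}{(\mu(t)+d(x,x_\infty))^a}\right|\leq C.$$

\noindent(ii.b) For $0\leq t\leq t'$, we have $C^{-1}(t'-t)-C\leq\ln\frac{\mu(t)}{\mu(t')}\leq C(t'-t)$.

\smallskip\noindent(ii.c) We have $Q_{g(t)}\,dv_{g(t)}\rightharpoonup\kappa\,\delta_{x_\infty}$, and for all $R\geq1$ and $t\geq0$,
$$\int_{M\setminus B(x_\infty,R\mu(t))}|Q_{g(t)}|\,dv_{g(t)}\leq CR^{-n(a-1)}.$$

\noindent(ii.d) If $t_k\to+\infty$, a subsequence of $u(\exp_{x_\infty}(\mu(t_k)z),t_k+s)+\ln\mu(t_k)$ converges in $C^\infty_{loc}(\rr^n\times\rr)$ to a nonstationary solution of $2\,\partial_sv=\kappa-e^{-nv}\Delta^{n/2}v$ such that $\int_{\rr^n}e^{nv}\,dz=1$ for all $s$.
\end{thm}

\noindent Thus the flow produces a single bubble, with no energy in the neck. This energy is not a multiple of $\Lambda$, although $\Ker P=\rr$, and it lies above the range found in \cite{robert}. The curvature bound is an analogue of Perelman's estimate for the K\"ahler--Ricci flow \cite{st}, whose proof rests on the maximum principle and on his entropy. We do not prove that the limits in {\it (ii.d)} are self-similar. For $\kappa=\Lambda$ and $\kappa\geq2\Lambda$, we only bound the curvature in the averaged sense of Theorem \ref{thm:asym}.

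\medskip\noindent We view $(E)$ as a gradient flow for the volume density in $H^{-n/2}$, as Br\'ezis \cite{brezis} did for second order diffusions. Two of our monotone quantities are modeled on the Mabuchi and Ding functionals of K\"ahler geometry \cite{ding}. The main new tool is a virial identity localized at an arbitrary scale, which bounds the speed of concentration (Lemma \ref{lem:speed}). It yields a scale invariant Lyapunov function, which we bound in Lemma \ref{lem:X}. For a second order mean field flow on surfaces, global existence without restriction on the mass is due to Cast\'eras \cite{casteras}.

\medskip\noindent Section \ref{sec:ex} contains examples, which prove the necessity in Theorem \ref{thm:global}. The sufficiency is proved in Section \ref{sec:prem}. Section \ref{sec:fixed} gathers estimates in which time plays no role. Theorems \ref{thm:asym} and \ref{thm:one} are proved in Sections \ref{sec:gen} and \ref{sec:one}. Integrals are taken on $M$ with respect to $dv_{g_0}$ unless otherwise stated, and $\bar f=\int f$. The letters $c,C$ stand for positive constants that may vary.

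\section{Examples of singularities}\label{sec:ex}
We set
$$w=nu,\qquad\rho=e^w,\qquad\PP=\frac2\Lambda P,\qquad q=\frac{2n}\Lambda Q_0,\qquad\beta=\int q=\frac{2n\kappa}\Lambda.$$
After multiplying time by $\Lambda/4$, equation $(E)$ becomes
\begin{equation}\label{eq:flow}
\partial_t\rho=\beta\rho-q-\PP w,\qquad\int\rho=1,
\end{equation}
and $\partial_tw=\frac{2n}\Lambda(\kappa-Q_g)$. Let $\Pi$ be the orthogonal projection on $\Ker P$, and let $G$ be defined by $G\PP=\PP G=1-\Pi$ and $G\Pi=0$. We define
$$E=\frac12\int w\PP w+\int qw,\qquad S=\int\rho\ln\rho\geq0,\qquad N=\int\rho\,G\rho.$$
It follows from \eqref{eq:flow} that
\begin{gather}
E'=-\int\rho\,(\partial_tw)^2,\qquad\partial_t\Pi\rho=\beta\,\Pi\rho-\Pi q,\label{eq:E}\\
\tfrac12N'=\beta N-\int\rho\,Gq-\int\rho\,(w-\Pi w).\label{eq:N}
\end{gather}

\subsection{Finite-time singularities due to the kernel}
Assume that \eqref{eq:K} fails for some $\varphi$. The function $\xi(t)=\int\varphi\rho$ is negative and solves $\xi'=\beta\xi+b$, where $b=-\int q\varphi>0$. If $\rho(0)$ is concentrated near a zero of $\varphi$, then $\xi(0)$ is close to $0$, and the solution of this linear equation vanishes in finite time. Hence $T<+\infty$.

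\subsection{Finite-time singularities due to the negative spectrum}
Assume that $P$ has a negative eigenvalue. Subtracting a constant from an eigenfunction gives $\psi_0\leq0$ with $\int\psi_0\PP\psi_0<0$. Since $\Pi$ has a smooth kernel and $\Pi1=1$, there is a finitely supported probability measure $\sigma$ with $|\Pi\sigma-1|<1/4$. Points have zero $H^{n/2}$-capacity. So, multiplying $\psi_0$ by a cut-off function, we get a smooth $\psi\leq0$ that vanishes near the support of $\sigma$ and satisfies $\int\psi\PP\psi<0$. For $A\geq0$, we take
$$\rho(0)=\frac{\rho_*e^{A\psi}}{\int\rho_*e^{A\psi}},$$
where $\rho_*>0$ is a fixed smooth probability density, weakly so close to $\sigma$ that $\rho(0)\leq2\rho_*$ and $|\Pi\rho(0)-1|\leq1/3$ for all $A$. The constants below do not depend on $A$. By \eqref{eq:E}, there is $t_0>0$ such that $1/2\leq\Pi\rho\leq2$ for $t<\min(t_0,T)$.

Since $P$ has finitely many negative eigenvalues, we have $N\geq-C$ and $E\geq-C(1+\|w\|_{L^1})^2$. For $A$ large, $E(t)\leq E(0)\leq-cA^2$, so that $\|w(t)\|_{L^1}\geq cA$. As $\int w^+\leq1$, we get $\int\rho\,\Pi w=\int w\,\Pi\rho\leq C-cA$. Then \eqref{eq:N} gives
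$$\tfrac12N'\leq\beta N+C-cA\quad\hbox{for }t<\min(t_0,T).$$
Since $N(0)\leq C$ and $N\geq-C$, we conclude that $T\leq C/A$ for $A$ large. These two examples prove the necessity in Theorem \ref{thm:global}.

\subsection{A manifold with infinite-time singularities}
The product of two closed hyperbolic surfaces of genera $2$ and $3$ has volume $32\pi^2$, $Q$-curvature $2/3$ and Paneitz operator $\Delta(\Delta-\frac23)$. Hence $\kappa=\frac43\Lambda$. For the Bolza surface and the Klein quartic, the first positive eigenvalue of $\Delta$ exceeds $2/3$, see \cite{su,fbp}, so that $P\geq0$ and $\Ker P=\rr$. Up to a scaling, Theorem \ref{thm:one} applies to their product, with $a=8/3$. It also applies to all nearby conformal classes.

\section{Preliminary estimates for $(E)$ and global existence}\label{sec:prem}
From now on $P\geq0$, and we write $\|f\|_\PP^2=\int f\PP f$.

\step{\ref{sec:prem}.1} We first bound the curvature by means of two inequalities for the measure $\rho$. Later on, they will hold uniformly although $\rho$ concentrates. We write $\|\cdot\|_p$ for the norm of $L^p(\rho\,dv_{g_0})$.

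\begin{lem}\label{lem:reg}
Let $w$ solve \eqref{eq:flow} on $[t_0,t_1)$, with $t_1\leq+\infty$. Assume that $E$ drops by at most $A$ on every subinterval of length at most one. Assume that at each time, for all $v\in C^\infty(M)$ and $p\geq2$,
\begin{equation}\label{eq:H}
\|v\|_p\leq A\sqrt p\,(\|v\|_\PP+\|v\|_2)\quad\hbox{and}\quad\|v\|_\infty\leq A(\|\rho^{-1}\PP v\|_2+\|v\|_2).
\end{equation}
Then $|\partial_tw|\leq C(A,\tau)$ on $M\times[t_0+\tau,t_1)$ for all $\tau>0$.
\end{lem}

\pf{lem:reg} We use the following form of Gronwall's lemma three times. If $\psi\geq1$, $\psi'\leq b\psi$, and the integrals of $\psi$ and $b\geq0$ on unit intervals are bounded, then $\psi$ is bounded after a delay $\tau/3$. Let $v=\partial_tw$ and $\xi=\partial_tv$. Differentiating \eqref{eq:flow} gives
\begin{equation}\label{eq:v}
\PP v=\rho\,(\beta v-v^2-\xi).
\end{equation}
Let $Z=e+\|v\|_2^2$ and $V=\|v\|_\PP+\|v\|_2$. By \eqref{eq:E}, $Z$ has bounded integrals on unit intervals, and by \eqref{eq:v},
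$$Z'=2\beta\|v\|_2^2-2\|v\|_\PP^2-\int\rho v^3.$$
We argue as Br\'ezis--Gallouet \cite{bg}. H\"older's inequality with $\epsilon=1/\ln(e+V)$ and \eqref{eq:H} give
$$\int\rho|v|^3\leq\|v\|_2^{2-\epsilon}\|v\|_{2+2/\epsilon}^{1+\epsilon}\leq CZV\sqrt{\ln(e+V)}\leq\tfrac12V^2+CZ^2\ln Z.$$
For the last inequality, distinguish whether or not $V\leq KZ^2$, with $K$ large. Therefore $Z'+\|v\|_\PP^2\leq CZ^2\ln Z$. Gronwall's lemma for $\psi=\ln Z$ bounds $Z$, and then the integrals of $\|v\|_\PP^2$. Next, by \eqref{eq:v} and \eqref{eq:H},
$$(\|v\|_\PP^2)'=2\int\rho\,\xi\,(\beta v-v^2-\xi)\leq-\|\xi\|_2^2+C(1+\|v\|_\PP^2)^2.$$
This bounds $\|v\|_\PP$, hence each $\|v\|_p$ with $p<\infty$, and also the integrals of $\|\xi\|_2^2$. Differentiating \eqref{eq:v}, we finally get
$$(\|\xi\|_2^2)'=-2\|\xi\|_\PP^2+\int\rho\,(2\beta\xi^2-5v\xi^2+2\beta v^2\xi-2v^3\xi)\leq C(1+\|\xi\|_2^2),$$
because $\int\rho|v|\xi^2\leq C\|\xi\|_4\|\xi\|_2\leq C(\|\xi\|_\PP+\|\xi\|_2)\|\xi\|_2$. So $\|\xi\|_2$ is bounded. We conclude with \eqref{eq:v} and the second inequality in \eqref{eq:H}.\fin

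\step{\ref{sec:prem}.2} It follows that a bound in $H^{n/2}$ is enough, as in \cite{brendle}.

\begin{lem}\label{lem:smooth}
If $\|w(t)\|_{H^{n/2}}\leq A$ on $[t_0,t_1)$, then for all $j\in\nn$ and $\tau>0$, $w$ is bounded in $C^j(M\times[t_0+\tau,t_1))$ in terms of $A$, $j$ and $\tau$.
\end{lem}

\pf{lem:smooth} The Adams--Fontana inequality \cite{fontana} states that $\int e^{cv^2}\leq C$ if $\|v\|_{H^{n/2}}\leq1$. So $\rho$ and $\rho^{-1}$ are bounded in each $L^p$, and $\|v\|_{L^p}\leq C\sqrt p\,\|v\|_{H^{n/2}}$. Elliptic theory gives
$$\|v\|_{H^{n/2}}\leq C(\|v\|_\PP+\|v\|_{L^1})\quad\hbox{and}\quad\|v\|_\infty\leq C(\|\PP v\|_{L^{3/2}}+\|v\|_{L^1}).$$
Thus \eqref{eq:H} follows from H\"older's inequality, and $\partial_tw$ is bounded by Lemma \ref{lem:reg}. By \eqref{eq:flow}, $w$ is then bounded in each $W^{n,p}(M)$, so it is uniformly Lipschitz in space and time. We conclude with the Schauder estimates for $\partial_tw+e^{-w}\PP w=\beta-qe^{-w}$.\fin

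\step{\ref{sec:prem}.3} We prove the sufficiency in Theorem \ref{thm:global}. Assume that \eqref{eq:K} holds and that $T<+\infty$. Here the constants may depend on $T$ and on the initial metric. If $\varphi\in\Ker P$ and $\max\varphi=0$, then $(\int\varphi\rho)'\leq\beta\int\varphi\rho$. Since $\Ker P$ is finite dimensional, there is $c_0>0$ such that, for all these $\varphi$,
$$\int\varphi\rho\leq e^{\beta t}\int\varphi\rho(0)\leq-2c_0\|\varphi\|_\infty\quad\hbox{on }[0,T).$$
Write $w=w^\perp+\varphi+b$, where $w^\perp=w-\Pi w$ and $b=\max\Pi w$. Let $W(t)=1+\sup_{[0,t]}\|w\|_\PP$, so that $\|w^\perp\|_{H^{n/2}}\leq CW$. We have $|\varphi|\leq c_0\|\varphi\|_\infty$ on a ball of fixed radius around a zero of $\varphi$. Jensen's inequality on this ball gives $b\leq c_0\|\varphi\|_\infty+CW$. Hence
\begin{equation}\label{eq:perp}
\int\rho\,w^\perp=S-\int\varphi\rho-b\geq2c_0\|\varphi\|_\infty-b\geq c_0\|\varphi\|_\infty-CW.
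\end{equation}
By \eqref{eq:N}, $N'\leq2\beta N+CW$, and so $N\leq CW$. Then $\int\rho\,w^\perp\leq\|w\|_\PP\sqrt N\leq CW^{3/2}$, and \eqref{eq:perp} gives $\|\varphi\|_\infty+|b|\leq CW^{3/2}$. As $E\leq E(0)$, we get
$$\|w\|_\PP^2\leq C+C\|w\|_{L^1}\leq CW^{3/2}.$$
So $W$ is bounded, and $w$ is bounded in $H^{n/2}$. By Lemma \ref{lem:smooth}, the solution extends past $T$, a contradiction. Theorem \ref{thm:global} is proved.\fin

\section{Estimates at a fixed time}\label{sec:fixed}
In the rest of the paper, $P\geq0$, $\Ker P=\rr$ and $\beta\geq2n$. We write $\|\sigma\|_*^2=\int\sigma G\sigma$, so that $|\int f\sigma|\leq\|f\|_\PP\|\sigma\|_*$ when $\int\sigma=0$. All radii are bounded by a fixed multiple of the diameter of $M$. We often use the entropy inequality for probability densities $\nu,\nu'$:
\begin{equation}\label{eq:ent}
\int\psi\,\nu'\leq\int\nu'\ln\frac{\nu'}\nu+\ln\int e^\psi\nu.
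\end{equation}

\step{\ref{sec:fixed}.1} We start with the Green's function $G(x,z)$, the kernel of $G$. In normal coordinates centered at any $z\in M$, we have, uniformly in $z$,
\begin{equation}\label{eq:coord}
\PP=\frac2\Lambda\Delta_{\rr^n}^{n/2}+\sum_{1\leq|\alpha|\leq n}b_\alpha\partial^\alpha,\qquad b_\alpha=O(1),\qquad b_\alpha=O(|x|)\hbox{ if }|\alpha|=n.
\end{equation}
Fix a cut-off function $0\leq\chi\leq1$, equal to $1$ near $0$ and supported below the injectivity radius. With $d=d(\cdot,z)$, we get $\PP(-\chi(d)\ln d)=\delta_z+O(d^{1-n})$. By elliptic theory, $G(\cdot,z)+\chi(d)\ln d$ is uniformly H\"older continuous. By symmetry, $G(x,z)+\ln d(x,z)$ is continuous on $M\times M$. We also note that, by the triangle inequality,
\begin{equation}\label{eq:tri}
\left|\ln\frac{d(x,z)}{r+d(x,x_0)}\right|\leq\ln\Big(1+\frac r{d(x,z)}\Big)+\ln\Big(1+\frac{d(x_0,z)}r\Big).
\end{equation}

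\begin{lem}\label{lem:tame}
Let $\nu$ be a bounded probability density, $x_0\in M$ and $r>0$. Assume that
$$\int\frac r{d(x,z)}\,\nu(z)\,dz\leq A\ \hbox{ for all }x\in M,\qquad\int\frac{d(x_0,z)}r\,\nu(z)\,dz\leq A.$$
Then, with constants depending on $A$,

\smallskip(a) $G\nu=-\ln(r+d(\cdot,x_0))+O(1)$, and $\|G\sigma\|_\infty\leq C\|\sigma/\nu\|_{L^2(\nu)}$ if $\int\sigma=0$;

\smallskip(b) $\ln\int e^f\nu\leq\int f\nu+\|f\|_\PP^2+C$ for all continuous $f\in H^{n/2}$;

\smallskip(c) $\|f-\int f\nu\|_{L^p(\nu)}\leq C\sqrt p\,\|f\|_\PP$ for these $f$ and all $p\geq2$.
\end{lem}

\pf{lem:tame} Let $G_x=G(x,\cdot)+\ln(r+d(x,x_0))$. By \eqref{eq:tri} and the Cauchy--Schwarz inequality, $\int e^{|G_x|/2}\nu\leq C$. This gives (a). Let $\nu'=e^f\nu/\int e^f\nu$ and $H=\int\nu'\ln(\nu'/\nu)$. By \eqref{eq:ent}, $|G(\nu'-\nu)(x)|\leq\int|G_x|(\nu'+\nu)\leq2H+C$, so $\|\nu'-\nu\|_*^2\leq4H+C$. Hence
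$$\ln\int e^f\nu-\int f\nu=\int f(\nu'-\nu)-H\leq\|f\|_\PP\sqrt{4H+C}-H\leq\|f\|_\PP^2+C.$$
This is (b). Applying it to $\pm\sqrt p\,f/\|f\|_\PP$ gives (c).\fin

\medskip\noindent The lemma applies, with a uniform $A$, to the uniform probability density $\nu_{x,r}$ on $B(x,r)$. Writing $f_{x,r}=\int f\nu_{x,r}$, we deduce from (a) that
\begin{equation}\label{eq:mean}
|f_{x,r}-f_{x',r'}|^2\leq\|f\|_\PP^2\|\nu_{x,r}-\nu_{x',r'}\|_*^2\leq\|f\|_\PP^2\Big(\ln\frac{(r+r'+d(x,x'))^2}{rr'}+C\Big).
\end{equation}
Let $\rho,\rho'$ be bounded probability densities, and let $L\geq2$. Testing $\rho-\rho'$ against $G(\nu_{x,r}-\nu_{x,Lr})=\ln\frac{Lr+d(\cdot,x)}{r+d(\cdot,x)}+O(1)$, we get
\begin{equation}\label{eq:transfer}
\int_{B(x,r)}\rho\leq\int_{B(x,Lr)}\rho'+C\,\frac{1+\|\rho-\rho'\|_*}{\sqrt{\ln L}}.
\end{equation}

\step{\ref{sec:fixed}.2} Let $\rho=e^w$ be any smooth probability density. We set $h=-Gq$ and
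$$\phi=G\rho,\qquad f=\beta\phi+h-w,\qquad Y=\|f\|_\PP^2.$$
Then $\PP f=\beta\rho-q-\PP w$, so $Y$ measures the failure of the $Q$-curvature to be constant. We also set
\begin{gather*}
m(x,r)=\int_{B(x,r)}\rho,\qquad U(x,r)=-\int\ln(r+d(x,z))\rho(z)\,dz,\\
\Theta(x,r)=r^n\exp(\beta U(x,r)-f_{x,r}),\\
K_r=\frac{\chi(d)}2\ln\Big(1+\frac{r^2}{d^2}\Big),\qquad N_r=\iint K_r(x,z)\rho(x)\rho(z),
\end{gather*}
where $d=d(x,z)$. Note that $K_r=\ln(1+r/d)+O(1)$.

\begin{lem}\label{lem:theta}
Assume that $Y\leq A$. With constants depending on $A$, the following holds.

\smallskip(a) We have $\phi\geq U(x,r)-C$ on $B(x,r)$, and $\Theta(x,r)\leq Cm(x,r)$.

\smallskip(b) If $4\beta m(x,2r)\leq1$, or if $N_r\leq1$, then
$$\int_{B(x,r)}e^{\beta\phi}\leq Cr^ne^{\beta U(x,r)}\quad\hbox{and}\quad m(x,r)^2+r^n\int_{B(x,r)}\rho^2\leq C\,\Theta(x,r)^2.$$
The first of these bounds does not use $Y\leq A$.

\smallskip(c) If $r'\geq r$, then $\Theta(x,r')\leq C\,\Theta(x,r)(r'/r)^{n+1-\beta m(x,r)}$.

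\smallskip(d) If $r+r'+d(x,x')\leq A\min(r,r')$, then $\Theta(x',r')\leq C\,\Theta(x,r)$.
\end{lem}

\pf{lem:theta} Point (a) follows from the triangle inequality and Jensen's inequality. Points (c) and (d) follow from \eqref{eq:mean}, together with $U(x,r')\leq U(x,r)-m(x,r)\ln\frac{r'}{2r}$ in case (c). We prove (b). On $B(x,r)$ we have $\phi\leq U(x,r)+\psi+C$, where
$$\psi=\int_{B(x,2r)}\ln\frac{4r}{d(\cdot,z)}\,\rho(z)\,dz.$$
By H\"older's inequality and Lemma \ref{lem:tame}(b), it suffices to bound $\int e^{4\beta\psi}\nu_{x,r}$. If $4\beta m(x,2r)\leq1$, this follows from Jensen's inequality. If $N_r\leq1$, let $\sigma=\rho\,1_{B(x,2r)}-m(x,2r)\nu_{x,2r}$. Then $G\sigma=\psi+O(1)$ on $B(x,2r)$, so $\|G\sigma\|_\PP^2=\int\sigma G\sigma\leq N_r+C$. Since $\psi_{x,r}=O(1)$, we conclude with Lemma \ref{lem:tame}(b).\fin

\step{\ref{sec:fixed}.3} A ball that holds enough of the mass forces $\rho$ to decay around it.

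\begin{lem}\label{lem:tail}
Assume that $Y\leq A$ and $N_r\leq1$. Let $\alpha\geq n$, $\delta>0$ and $L\geq R\geq2$. If
$$\beta m(x_0,Rr)\geq\alpha+2\delta\quad\hbox{and}\quad\beta m(x_0,4Lr)\leq2\alpha+2\delta,$$
then $m(x_0,2Lr)-m(x_0,Lr)\leq C(A,R,\delta)L^{-\delta}$.
\end{lem}

\pf{lem:tail} Let $\Omega=\{x:Lr/2\leq d(x,x_0)\leq3Lr\}$. Write $\rho$ as a sum $\rho_0+\rho_1+\rho_2$ of nonnegative functions as follows: $\rho_0$ is supported in $B(x_0,Rr)$ and $\beta\int\rho_0=\alpha+2\delta$, $\rho_1$ is the rest of $\rho$ in $B(x_0,4Lr)$, and $\rho_2$ is the part outside. Then $\beta\int\rho_1\leq\alpha$. For $x\in\Omega$, the ratio $\frac{r+d(x_0,z)}{r+d(x,z)}$ is bounded on the three supports by $C/L$, by $\frac{8Lr}{r+d(x,z)}$, which is at least $1$, and by $4$, respectively. By Jensen's inequality,
$$e^{\beta(U(x,r)-U(x_0,r))}\leq CL^{-\alpha-2\delta}\int\Big(\frac{8Lr}{r+d(x,z)}\Big)^\alpha\frac{\rho_1(z)}{\int\rho_1}\,dz,$$
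where the integral is replaced by $1$ if $\rho_1=0$. As $\alpha\geq n$, the integral of the right-hand side over $\Omega$ is at most $Cr^nL^{-2\delta}\ln L$. Moreover $\Theta(x_0,r)\leq C$, and $|f_{x,r}-f_{x_0,r}|\leq C\sqrt{\ln L}$ by \eqref{eq:mean}. With Lemma \ref{lem:theta}(b), we get
$$m(x_0,2Lr)-m(x_0,Lr)\leq\frac C{r^n}\int_\Omega m(x,r)\,dx\leq\frac C{r^n}\int_\Omega\Theta(x,r)\,dx\leq CL^{-\delta}.\eqno{\Box}$$

\step{\ref{sec:fixed}.4} We now rescale. Given densities $\rho_k$, points $x_k$ and radii $r_k\to0$, we write $x=\exp_{x_k}(r_kz)$ for $z\in\rr^n$, and
$$\hat\rho_k(z)=r_k^n\rho_k(x),\qquad\hat\phi_k(z)=\phi_k(x)-\phi_k(x_k),\qquad\hat f_k(z)=f_k(x)-(f_k)_{x_k,r_k}.$$

\begin{lem}\label{lem:resc}
Assume that $Y_k\leq A$ and that $\hat\rho_k\rightharpoonup\hat\rho\neq0$ weakly in $L^2_{loc}(\rr^n)$. Then $\hat\phi_k$ converges locally uniformly to $\hat\phi(z)=\int_{\rr^n}\ln\frac{|z'|}{|z-z'|}\hat\rho(z')\,dz'$, and $\hat f_k$ converges in $L^2_{loc}$ to a function $\hat f$. This function has mean zero on the unit ball, $\|\nabla\hat f\|_{L^n(\rr^n)}\leq C\liminf\sqrt{Y_k}$, and $\hat f-\beta\hat\phi+\ln\hat\rho$ is constant.
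\end{lem}

\pf{lem:resc} The regular part of $G$ contributes $o(1)$ to $\hat\phi_k(z)$, and the mass outside $B(x_k,Lr_k)$ contributes $O(|z|/L)$. The convergence of $\hat\phi_k$ then follows from the weak convergence in $L^2_{loc}$. Since $\|\nabla f_k\|_{L^n}\leq C\|f_k\|_\PP$ and this norm is scale invariant, a subsequence of $\hat f_k$ converges in $L^2_{loc}$ and almost everywhere. We have $\hat\rho_k=\exp(\beta\hat\phi_k-\hat f_k+c_k+o(1))$ for some constants $c_k$, which are bounded because the weak limit is finite and nonzero. This identifies $\hat f$, so the whole sequence converges.\fin

\step{\ref{sec:fixed}.5} The next lemma is the quantization theorem of \cite{ls,dr,malchiodi,mar2}, in the form that we need. For Palais--Smale sequences on surfaces, see Malchiodi--Malizia--Martinazzi \cite{mmm}.

\begin{lem}\label{lem:quant}
If $Y_k\to0$ and $\int\rho_kG\rho_k\to+\infty$, then $J=\beta/2n$ is an integer, and a subsequence of $\rho_k$ converges weakly to $\frac1J\sum_{i=1}^J\delta_{x^i}$, for points $x^i$ that need not be distinct.
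\end{lem}

\pf{lem:quant} We pass to subsequences freely. Define the continuous function $\lambda_k$ by $4\beta m_k(x,2\lambda_k(x))=1$. Then $\min\lambda_k\to0$, since otherwise $\rho_k$ would be bounded in $L^2$ by Lemma \ref{lem:theta}. We call a sequence $(x_k)$ a bubble if $r_k=\lambda_k(x_k)\to0$ and, for each $L$, $\lambda_k\geq r_k/2$ on $B(x_k,Lr_k)$ for $k$ large. By Lemmas \ref{lem:theta} and \ref{lem:resc}, $\hat\rho_k$ then converges to $\hat\rho=ce^{\beta\hat\phi}$. Up to a constant, $v=\frac1n\ln\hat\rho$ solves $\Delta^{n/2}v=(n-1)!\,e^{nv}$, has finite volume, and differs from its logarithmic potential by a constant. Such solutions are round bubbles, by Lin \cite{lin} and Martinazzi \cite[Theorems 1 and 2]{mar1}. Hence $\beta\int\hat\rho=2n$.

Minimum points of $\lambda_k$ form a bubble. Assume that we have bubbles $(x_k^i)_{i\leq J}$, with radii $r_k^i$, such that $d(x_k^i,x_k^j)/r_k^i\to+\infty$ for $i\neq j$. Let $R_k=\min_id(\cdot,x_k^i)$. If $\max R_k/\lambda_k\to+\infty$, the maximum points form a new bubble, separated from the others in the same sense. Since each bubble has mass $2n/\beta$, the process stops, and then $\lambda_k\geq cR_k$.

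Fix $L_0$ such that $\beta m_k(x_k^i,L_0r_k^i)\geq2n-1$ for all $i$. If $R_k(x)=d(x,x_k^i)=d\geq L_0r_k^i$, then by Lemma \ref{lem:theta},
$$m_k(x,cd)\leq C\,\Theta_k(x,cd)\leq C\,\Theta_k(x_k^i,d)\leq C(r_k^i/d)^{n-2}.$$
Summing over dyadic annuli, the mass outside the balls $B(x_k^i,Lr_k^i)$ is $O(L^{2-n})$. Hence $2nJ/\beta=1$, and the lemma follows.\fin

\section{The case $\kappa\geq\Lambda$}\label{sec:gen}
We prove Theorem \ref{thm:asym}. Let $w$ be a solution of \eqref{eq:flow}, which is global by Theorem \ref{thm:global}. The constants may depend on it.

\step{\ref{sec:gen}.1} The flow reads $\partial_t\rho=\PP f$, that is $\partial_t\phi=f-\bar f$. In particular $\|\partial_t\rho\|_*^2=Y$. We set
$$\FF=S-\frac\beta2N-\int h\rho.$$
Then $\FF'=-\int f\,\partial_t\rho=-Y$. Since $\PP h=\beta-q$, we have $\|w-h\|_\PP^2=2E-2\beta\bar w+\|h\|_\PP^2$. Expanding $Y=\|\beta\phi-(w-h)\|_\PP^2$, we obtain
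\begin{equation}\label{eq:Y}
Y=2E-2\beta\FF+\|h\|_\PP^2,\qquad\hbox{and so}\qquad Y'\leq2\beta Y.
\end{equation}
As $E$ and $\FF$ are nonincreasing, $S+Y\leq C(1+N)$. Also $w=\beta\phi+h-f$, and $0\leq-\bar w\leq\|w\|_\PP^2+C$ by Lemma \ref{lem:tame}(b). Therefore
\begin{equation}\label{eq:byN}
S+Y+\|w\|_\PP^2+|\bar w|\leq C(1+N).
\end{equation}

\step{\ref{sec:gen}.2} We claim that (i) holds if $N(t_k)$ is bounded for some $t_k\to+\infty$. Indeed, $\FF$ is then bounded from below, so $Y$ is integrable, and $Y\to0$ by \eqref{eq:Y}. Hence $N=\|\rho\|_*^2$ is bounded on the intervals $[t_k,t_k+2]$. By \eqref{eq:byN} and Lemma \ref{lem:smooth}, a subsequence of $w(t_k+1)$ converges smoothly to a stationary solution $w_\infty$.

The rest is the argument of Simon \cite{simon}, used for this flow in \cite{brendle}. The functional $E-\beta\ln\int e^w$ is analytic, with an elliptic Hessian. So there are $\vartheta\in(0,\frac12]$ and a neighborhood of $w_\infty$ in $H^n$ where $|E-E(w_\infty)|^{1-\vartheta}\leq C\|\PP f\|_{L^2}$ whenever $\int e^w=1$. While $w(t)$ lies in this neighborhood, $\|\partial_tw\|_{L^2}\leq-C\frac d{dt}(E-E(w_\infty))^\vartheta$. By Lemma \ref{lem:smooth} and interpolation, $w(t)$ stays there for $t\geq t_k+1$ when $k$ is large, and it converges smoothly to $w_\infty$. This proves the claim.

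\medskip\noindent From now on, we assume that $N(t)\to+\infty$.

\step{\ref{sec:gen}.3} At each time, $N_r$ increases from $0$ to $+\infty$ with $r$. We define the concentration scale $r(t)$ by $N_{r(t)}=1$, and we set $\ell=-\ln r(t)$. Since $N\leq N_1+C$, we have $r(t)\leq1$ for $t$ large. Since $G=K_r-\ln(r+d)+O(1)$, we get
\begin{equation}\label{eq:Nl}
N=\ell-\LL+O(1),\qquad\hbox{where }\LL=\iint\ln\Big(1+\frac{d(x,z)}{r(t)}\Big)\rho(x)\rho(z)\geq0.
\end{equation}
In particular $r(t)\to0$. With $r=r(t)$ and $a_r(x,z)=\frac{2^n}{|\mathbb S^n|}\,r^n(r^2+d(x,z)^2)^{-n}$, we let
$$I=\frac12\iint a_r(x,z)\,(\rho(x)-\rho(z))\,(w(x)-w(z))\geq0.$$

\begin{lem}\label{lem:speed}
There is $C_0>0$ such that, for $t$ large,
$$\ell'\leq C_0-I\qquad\hbox{and}\qquad m_*:=\sup_xm(x,r(t))\geq\frac c{1+I}.$$
\end{lem}

\pf{lem:speed} We begin with $m_*$. Let
$$\Gamma=r\,\partial_rN_r=\iint\chi(d)\,\frac{r^2}{r^2+d^2}\,\rho(x)\rho(z),$$
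so that $\Gamma\leq1$ and $m_*^2/5\leq\Gamma\leq Cm_*+1/4$. Comparing the kernels, we get
$$1=N_r\leq\Gamma+\iint_{d\leq r}\ln\frac rd\ \rho(x)\rho(z).$$
Fix $x$ and let $B=B(x,r)$. By \eqref{eq:ent} and Jensen's inequality,
\begin{align*}
\int_B\ln\frac r{d(x,\cdot)}\,\rho&\leq Cm_*+\int_B\rho\,(w-w_{x,r})\\
&=Cm_*+\frac1{2|B|}\iint_{B\times B}(\rho(z)-\rho(z'))(w(z)-w(z')).
\end{align*}
We have $|B|^{-1}\leq Ca_r$ on $B\times B$. For given $z$, the set of $x$ such that $z\in B$ has mass at most $m_*$. Integrating against $\rho(x)$, we obtain $1\leq\frac14+Cm_*(1+I)$, which is the second claim.

We now differentiate $N_r$ in time, at fixed $r$. On $\rr^n$, the function $k_r=\frac12\ln(1+r^2/|x|^2)$ satisfies $\frac2\Lambda\Delta^{n/2}k_r=\delta_0-a_r(\cdot,0)$, by the equation of the round bubble. Also $|\nabla^jk_r|\leq C|x|^{-j}\min(1,r^2/|x|^2)$ for $j\geq1$. By \eqref{eq:coord},
$$\PP K_r(\cdot,z)=\delta_z-a_r(\cdot,z)+e_r(\cdot,z),\qquad|e_r|\leq Cr^{1/2}d^{1/2-n}.$$
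We test this identity against $w-w(z)$, integrate against $\rho(z)$, and use the symmetry of $a_r$. With \eqref{eq:flow}, this gives
$$\frac12\partial_tN_r=\beta N_r-I-\iint q(x)K_r(x,z)\rho(z)-\iint e_r(x,z)(w(x)-w(z))\rho(z).$$
By \eqref{eq:byN} and \eqref{eq:Nl}, the last two terms are bounded by
$$Cr^{1/2}\Big(1+\|w\|_{L^{4n}}+\int|w|\rho\Big)\leq Cr^{1/2}(1+\ell)\leq1.$$
Differentiating $N_{r(t)}=1$, we thus find $\Gamma\ell'=\partial_tN_r\leq2(\beta+1-I)$. If $I\geq2(\beta+1)$, then $\ell'\leq-I$. Otherwise $\Gamma\geq m_*^2/5\geq c$, and $\ell'\leq C$. This proves the first claim.\fin

\step{\ref{sec:gen}.4} Low energy forces concentration. This is a quantitative version of the improved Moser--Trudinger inequalities of Chen--Li \cite{cl} and \cite{dm}.

\begin{lem}\label{lem:low}
There is $c>0$ such that, if $-E$ is large and $\delta=e^{cE}$, then $\rho$ has mass at most $\delta$ outside some $\lfloor\beta/2n\rfloor$ balls of radius $4\delta$.
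\end{lem}

\pf{lem:low} Let $J=\lfloor\beta/2n\rfloor+1$. Cover $M$ by at most $C_1\delta^{-n}$ balls of radius $\delta$, and call a ball heavy if its mass is at least $\delta^{n+1}/C_1$. The other balls have total mass at most $\delta$. Take a maximal family of heavy balls whose centers are at least $3\delta$ apart. If it has fewer than $J$ members, we are done.

Otherwise let $B_1,\dots,B_J$ be members. Let $\nu_i$ be the normalized restriction of $\rho$ to $B_i$, let $S_i=\int\nu_i\ln\nu_i$, and let $\nu=\frac1J\sum\nu_i$. From $\|w-h-\beta G\nu\|_\PP^2\geq0$ we get
$$E\geq\beta\int w\nu-\frac{\beta^2}2\int\nu G\nu-C.$$
We have $\int w\nu_i\geq S_i+(n+1)\ln\delta-C$, and $\int\nu_iG\nu_j\leq C-\ln\delta$ for $i\neq j$. Since $\beta/2J<n$, \eqref{eq:ent} with $\psi=\frac\beta{2J}G(x,\cdot)$ gives $\int\nu_iG\nu_i\leq\frac{2J}\beta S_i+C$. The terms $S_i$ cancel, and $E\geq C\ln\delta-C$. This is impossible if $c$ is small and $-E$ is large.\fin

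\step{\ref{sec:gen}.5} We prove that (ii) holds. By Lemma \ref{lem:speed}, $\ell\leq C_0t+C$. For $r'<r(t)/2$ we have $1=N_{r(t)}\geq m(x,r')^2\ln\frac{r(t)}{2r'}$, which gives the limit in (ii). By \eqref{eq:Nl} and \eqref{eq:Y}, $\FF$ and $E$ are bounded from below by $-C(1+t)$. With \eqref{eq:E}, this bounds the double integral.

If $\FF$ is bounded from below, then $Y\to0$, and $\delta(t)$ exists by Lemma \ref{lem:quant}. Otherwise, we average \eqref{eq:Y} over $[t/2,t]$ and get, for $t\geq1$,
\begin{equation}\label{eq:EF}
E(t)\leq\beta\FF(t/2)+\frac{\FF(t/2)-\FF(t)}t\leq\beta\FF(t/2)+C.
\end{equation}
So $E\to-\infty$, and $\delta(t)$ is given by Lemma \ref{lem:low}.

Assume finally that $\beta\notin2n\nn$. By Lemma \ref{lem:quant},
\begin{equation}\label{eq:Ylow}
Y\geq c\quad\hbox{for }t\hbox{ large}.
\end{equation}
Then $E\leq-ct$ for $t$ large by \eqref{eq:EF}. The two rates follow from Lemma \ref{lem:low} and \eqref{eq:E}. By Lemma \ref{lem:quant} again, $\FF$ has a lower bound $\FF_*$ on the set of stationary solutions. So (ii) holds if and only if $\FF(t)<\FF_*$ for some $t$, which is an open condition on the initial metric. Since $\FF(\nu_{x,r})=(\frac\beta2-n)\ln r+O(1)$, it is satisfied by smooth positive approximations of $\nu_{x,r}$ for $r$ small. Theorem \ref{thm:asym} is proved.\fin

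\section{The case $\Lambda<\kappa<2\Lambda$}\label{sec:one}
We prove Theorem \ref{thm:one}. Here $2n<\beta<4n$. The curvature is bounded in case (i), so we consider a solution in case (ii). We fix $T_0$ so large that Lemma \ref{lem:speed} and \eqref{eq:Ylow} hold for $t\geq T_0$. We write $r=r(t)$.

\step{\ref{sec:one}.1} We build a scale invariant Lyapunov function. Let
$$\DD=\frac\beta2N-\ln\int e^{\beta\phi+h},\qquad\tilde\rho=\frac{e^{\beta\phi+h}}{\int e^{\beta\phi+h}},\qquad H=\int\rho\ln\frac\rho{\tilde\rho}=\FF-\DD\geq0.$$
Since $\partial_t\phi-\ln(\tilde\rho/\rho)$ is constant in space,
$$\DD'=\beta\int(\rho-\tilde\rho)\ln\frac{\tilde\rho}\rho\leq-\beta H.$$
We set $\gamma=\frac\beta2-n>0$, $\theta=\frac\gamma{2\beta}$ and
$$X=(\FF+\gamma\ell)+\theta\,(\DD+\gamma\ell).$$
Then
\begin{equation}\label{eq:X'}
X'\leq-Y-\theta\beta H+(1+\theta)\gamma\,\ell'.
\end{equation}
By \eqref{eq:Nl}, $\FF+\gamma\ell=\int\rho\ln(r^n\rho)+\frac\beta2\LL+O(1)$. We apply \eqref{eq:ent} with $\nu=1$, $\nu'=\rho$ and $\psi=-(n+\frac\gamma2)\ln(1+d(x,\cdot)/r)$, and we integrate against $\rho(x)$. This gives $\int\rho\ln(r^n\rho)\geq-(n+\frac\gamma2)\LL-C$, hence $\FF+\gamma\ell\geq\frac\gamma2\LL-C$. By Lemma \ref{lem:theta}(b) and Jensen's inequality,
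$$\int e^{\beta\phi}\leq C\int e^{\beta U(x,r)}\,dx\leq C\iint(r+d(x,z))^{-\beta}\rho(z)\leq Cr^{n-\beta},$$
hence $\DD+\gamma\ell\geq-\frac\beta2\LL-C$. Using also $\DD\leq\FF$ and Jensen's inequality, we obtain
\begin{equation}\label{eq:Xbd}
\frac\gamma4\LL-C\leq X\leq(1+\theta)\Big(\ln\int r^n\rho^2+\frac\beta2\LL+C\Big).
\end{equation}
Note that $\int r^n\rho^2\leq C(A)$ whenever $Y\leq A$, by Lemma \ref{lem:theta} and a covering.

\step{\ref{sec:one}.2} When the dissipation is bounded, a definite mass sits at the scale $r$.

\begin{lem}\label{lem:core}
For each $A>0$, there are $R_0\geq2$ and $\delta_0>0$ with the following property. At every large time at which $H+I\leq A$, some $x\in M$ satisfies $\beta m(x,R_0r)\geq n+4\delta_0$.
\end{lem}

\pf{lem:core} By Lemma \ref{lem:speed}, there is a ball $B=B(x,r)$ with $\int_B\rho\geq c$. Since $H\leq A$, \eqref{eq:ent} with $\psi$ a large multiple of $1_B$ gives $\int_B\tilde\rho\geq c$. Assume that $\beta m(x,2^Jr)\leq n+1/J$ for some integer $J$. For $1\leq i\leq J$ we then have
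$$\beta U(x,2^ir)\geq\beta U(x,r)-\beta m(x,2^ir)\ln2^i-C\geq\beta U(x,r)-n\ln2^i-C.$$
By Lemma \ref{lem:theta}(a) and (b), each annulus $B(x,2^ir)\setminus B(x,2^{i-1}r)$ has $\tilde\rho$-mass at least $c\int_B\tilde\rho\geq c$, with $c$ independent of $J$. This is impossible if $J$ is large.\fin

\step{\ref{sec:one}.3} We come to the main estimate. The idea is that, if $X$ were to grow, the smallest bubble would have to shrink while holding at most half of the volume. But a bubble with so little volume cannot shrink.

\begin{lem}\label{lem:X}
The function $X$ is bounded on $[T_0,+\infty)$.
\end{lem}

\pf{lem:X} By \eqref{eq:Xbd}, $X$ is bounded from below. Assume that there are $t_k\to+\infty$ such that $X(t_k)=\max_{[T_0,t_k]}X\to+\infty$, and let $r_k=r(t_k)$. We pass to subsequences freely.

\substep{\ref{sec:one}.3.1} We integrate \eqref{eq:X'} on $[t_k-s,t_k]$, and we use $X(t_k-s)\leq X(t_k)$, \eqref{eq:Ylow} and Lemma \ref{lem:speed}. We get $c_1,A>0$ such that, for $0\leq s\leq t_k-T_0$,
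\begin{equation}\label{eq:back}
c_1s\leq\ell(t_k)-\ell(t_k-s)\leq C_0s,\qquad\int_{t_k-s}^{t_k}(Y+H+I)\,dt\leq\frac A2\,s.
\end{equation}
Let $T\geq(2C_0+1)/c_1$ be a large number, to be chosen at the end, and let $\mathcal T_k=[t_k-2T^4,t_k]$. Constants that may depend on $T$ are written $C_T$. By \eqref{eq:back} and \eqref{eq:Y}, for $t,t'\in\mathcal T_k$ we have
\begin{equation}\label{eq:window}
r_k\leq r(t)\leq C_Tr_k,\quad N_{r_k}(t)\leq1,\quad Y(t)\leq C_T,\quad\|\rho(t)-\rho(t')\|_*\leq C_T|t-t'|.
\end{equation}

\substep{\ref{sec:one}.3.2} We claim that, for each $R>0$,
\begin{equation}\label{eq:half}
\limsup_{k\to+\infty}\ \sup_{t\in\mathcal T_k,\,x\in M}\ \int_{B(x,Rr_k)}\rho(t)\leq\frac12.
\end{equation}
Otherwise, by \eqref{eq:transfer} and \eqref{eq:window}, there are $R\geq2$, $\delta>0$ and points $x_k$ such that $\beta m(x_k,Rr_k)\geq\beta/2+2\delta$ at time $t_k$. Lemma \ref{lem:tail} with $\alpha=\beta/2$ applies for all $L\geq R$, and it bounds $\LL(t_k)$. Then $X(t_k)$ is bounded by \eqref{eq:Xbd}, a contradiction.

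\substep{\ref{sec:one}.3.3} We select one bubble. By \eqref{eq:back}, for $j=1,\dots,4$ there is a time $t_{k,j}\in[t_k-2T^j,t_k-T^j]$ at which $Y+H+I\leq A$. Lemma \ref{lem:core} gives points $x_{k,j}$ such that
\begin{equation}\label{eq:good}
\beta m(x_{k,j},R_0r(t_{k,j}))\geq n+4\delta_0\quad\hbox{at time }t_{k,j},
\end{equation}
where $R_0$ and $\delta_0$ do not depend on $T$. By \eqref{eq:transfer} and \eqref{eq:window}, there is $R_T$ such that
\begin{equation}\label{eq:always}
\beta m(x_{k,j},R_Tr_k)\geq n+2\delta_0\quad\hbox{at all times in }\mathcal T_k.
\end{equation}
As $n/\beta>1/4$, these four balls cannot be disjoint. So there are $i<j$ such that $d(x_{k,i},x_{k,j})\leq2R_Tr_k$. By \eqref{eq:back},
\begin{equation}\label{eq:shrink}
\ell(t_{k,i})-\ell(t_{k,j})\geq c_1T^j-2C_0T^i\geq T.
\end{equation}

\substep{\ref{sec:one}.3.4} We rescale $\rho(t_k+s)$ around $x_{k,i}$ at the scale $r_k$, for $s\in[-2T^4,0]$. By \eqref{eq:window} and Lemma \ref{lem:theta}, the functions $\hat\rho_k(s)$ are bounded in $L^2$. They are equicontinuous in $s$ for the weak topology, since a rescaled test function has bounded norm $\|\cdot\|_\PP$. So $\hat\rho_k(s)\rightharpoonup\hat\rho(s)$ uniformly in $s$, and $\hat\rho$ is weakly continuous in $s$. By \eqref{eq:transfer}, the mass $\hat m=\int_{\rr^n}\hat\rho(s)$ does not depend on $s$. By \eqref{eq:always} and \eqref{eq:half},
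\begin{equation}\label{eq:mass}
n+2\delta_0\leq\beta\hat m\leq\beta/2<2n.
\end{equation}
For the same reasons, Lemma \ref{lem:tail} applies with $\alpha=n$ and $\delta=\delta_0$, for each fixed $L\geq R_T$ and $k$ large. With Lemma \ref{lem:theta}, we get for all $L\geq1$ and $z\in\rr^n$
\begin{equation}\label{eq:limtail}
\int_{B(0,2L)\setminus B(0,L)}\hat\rho\leq C_TL^{-\delta_0},\qquad\|\hat\rho\|_{L^2(B(z,1))}\leq C_T\int_{B(z,1)}\hat\rho.
\end{equation}
We can therefore change $\hat\phi$ by a function of time and take $\hat\phi=-\ln|\cdot|*\hat\rho$. By \eqref{eq:tri} and \eqref{eq:limtail}, $|\hat\phi+\hat m\ln(1+|z|)|\leq C_T$. We define
$$\hat\DD(s)=\frac\beta2\int_{\rr^n}\hat\phi\hat\rho-\hat m\ln\int_{\rr^n}e^{\beta\hat\phi},\qquad\sigma(s)=\frac{\hat m\,e^{\beta\hat\phi}}{\int_{\rr^n}e^{\beta\hat\phi}}.$$
By dominated convergence, $\sigma$ is continuous in $s$ with values in $L^2$.

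We claim that $\hat\DD$ is nonincreasing. Let $s<s'$. Lemma \ref{lem:resc} allows us to pass to the limit in $\partial_t\phi=f-\bar f$, and so $\hat\phi(s')-\hat\phi(s)-\int_s^{s'}\hat f(\tau)\,d\tau$ is constant in space. The symmetry of the kernel and Jensen's inequality give
\begin{align*}
\hat\DD(s')-\hat\DD(s)&\leq\beta\int_{\rr^n}(\hat\phi(s')-\hat\phi(s))\Big(\frac{\hat\rho(s)+\hat\rho(s')}2-\sigma(s)\Big)\\
&=\beta\int_s^{s'}\!\!\int_{\rr^n}\hat f(\tau)\Big(\frac{\hat\rho(s)+\hat\rho(s')}2-\sigma(s)\Big)\,dz\,d\tau,
\end{align*}
since the last factor has integral zero. Now $\hat f-\ln(\sigma/\hat\rho)$ is constant in space, so that $\int\hat f(\tau)(\hat\rho(\tau)-\sigma(\tau))\leq0$. The gradient bound in Lemma \ref{lem:resc} shows that the family $\{\hat f(\tau)\}$ is relatively compact in $L^2_{loc}$, and that $\|\hat f(\tau)\|_{L^2(B(z,1))}\leq C_T\ln(2+|z|)$. By \eqref{eq:mass} and \eqref{eq:limtail}, the tails of the integrals above are uniformly small. So the continuity of $\hat\rho$ and $\sigma$ yields $\hat\DD(s')-\hat\DD(s)\leq o(s'-s)$, uniformly. Summing over fine partitions proves the claim.

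\substep{\ref{sec:one}.3.5} For $p\in\{i,j\}$, let $s_p$, $\lambda_p$ and $z_p$ be the limits of $t_{k,p}-t_k$, of $r(t_{k,p})/r_k$, and of the rescaled point $x_{k,p}$. At time $t_{k,p}$ we have $Y\leq A$ and \eqref{eq:good}. So the argument that gave \eqref{eq:limtail} applies at the scale $r(t_{k,p})$, with constants independent of $T$. It gives
$$\int_{\rr^n}\ln\Big(1+\frac{|z-z_p|}{\lambda_p}\Big)\hat\rho(s_p)\,dz\leq C,\qquad\lambda_p^n\int_{\rr^n}\hat\rho(s_p)^2\,dz\leq C.$$
By \eqref{eq:tri}, $\hat\phi(s_p)=-\hat m\ln(\lambda_p+|z-z_p|)+O(1)$. With \eqref{eq:mass}, we deduce that
$$\hat\DD(s_p)=-\hat m\Big(n-\frac{\beta\hat m}2\Big)\ln\lambda_p+O(1),$$
where $O(1)$ is independent of $T$. Since $s_j\leq s_i$, \eqref{eq:shrink} and \eqref{eq:mass} give
$$0\geq\hat\DD(s_i)-\hat\DD(s_j)\geq\frac14\Big(n-\frac\beta4\Big)T-C.$$
As $\beta<4n$, this is false for $T$ large. The lemma is proved.\fin

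\step{\ref{sec:one}.4} We bound the curvature. By Lemma \ref{lem:X} and \eqref{eq:Xbd}, $\LL$ is bounded. Integrating \eqref{eq:X'} and using \eqref{eq:Ylow} and Lemma \ref{lem:speed}, we get for $T_0\leq t\leq t'$
\begin{equation}\label{eq:rate}
\ell(t')-\ell(t)\geq c(t'-t)-C\qquad\hbox{and}\qquad\int_t^{t+1}Y\leq C.
\end{equation}
By \eqref{eq:Y}, $Y$ is bounded, and $E$ drops by a bounded amount on unit intervals. Since $\LL\leq C$, there are points $x(t)$ such that $m(x(t),Rr)\geq1-C/\ln R$ for all $R\geq2$. For $R$ large, Lemma \ref{lem:tail} applies for all $L\geq R$, with $\alpha=n$ and $\delta=(\beta-n-1)/2>1$. Hence $\int d(x(t),\cdot)\rho\leq Cr$. Moreover, $\int r^n\rho^2\leq C$ and $n>2$ imply $\int\rho/d(x,\cdot)\leq C/r$ for all $x$. So Lemma \ref{lem:tame} applies to $\nu=\rho(t)$, uniformly in $t$. Its points (c) and (a) give the two inequalities in \eqref{eq:H}. By Lemma \ref{lem:reg}, $\partial_tw$ is bounded, and therefore so is $Q_{g(t)}$.

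\step{\ref{sec:one}.5} We prove the remaining assertions. By Lemma \ref{lem:tame}(a), $f-\bar f=G(\rho\,\partial_tw)$ is bounded, and $\phi=-\ln(r+d(\cdot,x(t)))+O(1)$. Since $w=\beta\phi+h-f$ and $\int e^w=1$, it follows that
\begin{equation}\label{eq:point}
w=(\beta-n)\ln r-\beta\ln(r+d(\cdot,x(t)))+O(1).
\end{equation}
If $|t-t'|\leq1$, then $|w(t)-w(t')|\leq C$. By \eqref{eq:point}, $r(t)$ and $r(t')$ are then comparable, and $d(x(t),x(t'))\leq Cr(t)$. By \eqref{eq:rate}, $\sum_{j\geq0}r(t+j)\leq Cr(t)$. So $x(t)$ converges to a point $x_\infty$, and $d(x(t),x_\infty)\leq Cr(t)$. We can thus replace $x(t)$ by $x_\infty$ in \eqref{eq:point}, and $\mu(t)$ is comparable to $r(t)$. As $\beta=na$, this is {\it (ii.a)}.

Point {\it (ii.b)} follows from \eqref{eq:rate} and the bound on $\partial_tw$. Point {\it (ii.c)} follows from {\it (ii.a)}, {\it (ii.b)} and the bound on $Q_{g(t)}$. The rescaled functions in {\it (ii.d)} and their time derivatives are locally bounded. As in Lemma \ref{lem:smooth}, interior elliptic and parabolic estimates give a smooth limit $v$. It has volume one by {\it (ii.a)}. It is not stationary, because $v(0,s)\geq s/C-C$ for $s\geq0$ by {\it (ii.b)}. Theorem \ref{thm:one} is proved.\fin

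\end{document}
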